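# Quantum Mumford relations and the quantum cohomology of moduli spaces of bundles on a Riemann surface

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, and let $N$ be the moduli space of stable bundles on $\Sigma$ of rank $r\geq 2$ with a fixed determinant of degree $d$ prime to $r$.

We determine the small quantum cohomology ring of $N$ in every rank. It is the quotient of an algebra of tautological classes by the $q$-commutators of the Hall product, which is defined by the quot spaces on $\Sigma$. After inverting $q$, two explicit families of relations suffice. They involve only points and line bundles on $\Sigma$, and they deform Mumford's relations.

We solve these relations. Fix $n>0$ with $n\equiv -d \bmod r$. For $q\neq0$, the spectrum of the ring is the set of pairs of monic polynomials $P$, $U$ of degrees $r$ and $r(g-1)+n$ such that the roots of $P$ sum to zero and
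$$D\,\big(U^2-4(-1)^{r(g-1)}(-q)^nD^{g-1}\big)\ \text{ is a square},\qquad D:=P^2-4(-q)^r .$$
The eigenvalue of $c_1(N)$ at $(P,U)$ is $2r$ times the sum of the roots of $U$. The same ring computes non-abelian gauge theoretical invariants of the ruled surface $\mathbb P^1\times\Sigma$.

## 1 Introduction

### 1.1 The general set up

Let $M$ be the moduli space of stable bundles on $\Sigma$ of coprime rank $r\ge2$ and degree $d$, and let $N$ be a fibre of $\det:M\to{\rm Pic}^d$. Cohomology has complex coefficients throughout.

Rational curves in $M$ lie in the fibres of $\det$, and $c_1(N)$ is twice the ample generator of ${\rm Pic}(N)$ [R]. We weight a rational curve of Chern number $2k$ by $q^k$. This gives the small quantum cohomology ring
$$QH^*(M)=(H^*(M)[q],\star),\qquad \deg q=4 .$$
Restriction to $N$ is surjective with kernel generated by $H^1(M)$ [AB]. It respects $\star$, by deformation invariance of virtual classes. Hence $QH^*(N)=QH^*(M)/(H^1(M))$, and we work with $M$.

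Okonek and Teleman [OT] attach an algebra of tautological classes to a symplectic factorization problem, and evaluate it on moduli spaces of vortices. They ask how these invariants compare with the Gromov–Witten invariants of the quotient, and they ask for non-abelian formulae of Vafa–Intriligator type. For quot spaces on $\Sigma$, such formulae were proved in [MO]. We treat these questions for the factorization problem of Atiyah and Bott. Its quotient is $M$, and its vortices on $\mathbb P^1$ correspond to stable bundles on $\mathbb P^1\times\Sigma$. The quot spaces on $\Sigma$ will supply the relations.

For $\alpha=(s,e)$, let $\mathcal C_\alpha$ be the smooth connected stack of coherent sheaves of rank $s$ and degree $e$ on $\Sigma$, and put $H_\alpha:=H^*(\mathcal C_\alpha)$. If $s>0$, then $H_\alpha$ is the free graded-commutative algebra on the Künneth components of positive degree of the Chern classes $c_i$, $i\ge1$, of the universal sheaf [H].

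We abbreviate $\mathcal C:=\mathcal C_{(r,d)}$ and $H:=H_{(r,d)}$, and write $\mathcal E$ for the universal sheaf. Fix $p_0\in\Sigma$. Our algebra of tautological classes is
$$\mathbb A:=H/\big(c_1(\mathcal E|_{p_0})\big).$$

Let $\mathcal L$ be the tautological line bundle on $B\mathbb C^*$ and put $x:=c_1(\mathcal L)$. For a $K$-theory class $V$ of rank $v$ we put
$${\rm eu}(V\otimes\mathcal L^{\pm1}):=\sum_{i\geq0} c_i(V)(\pm x)^{v-i}.$$
Let $\ell_e$ be the tensor product of $\mathcal L$ with the Poincaré bundle on ${\rm Pic}^e\times\Sigma$ which is trivial over $p_0$. We need three Laurent series in $x^{-1}$:
$$Y(x):={\rm eu}(\mathcal E^\vee\otimes\mathcal L),\qquad F_e(x):=\frac1{{\rm eu}\,R{\rm Hom}(\ell_e,\mathcal E)},\qquad G_e(x):=\frac1{{\rm eu}\,R{\rm Hom}(\mathcal E,\ell_e)} .$$
Here duals are derived and $R{\rm Hom}$ is taken along $\Sigma$. The coefficients of $Y$ lie in $H\otimes H^*(\Sigma)$, and those of $F_e$, $G_e$ lie in $H\otimes H^*({\rm Pic}^e)$. We write $Y_0$ for the restriction of $Y$ to $p_0$, and $\tau:=c_1(T_\Sigma)$.

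### 1.2 Special cases

**The classical ring.** Atiyah and Bott proved that $\mathbb A\to H^*(M)$ is surjective [AB]. Mumford observed that $F_e$ restricts to a polynomial on $M$ when $e>d/r$. Kirwan proved that these relations are complete in rank two [K]. They are incomplete in higher rank. The complete system of Earl and Kirwan [EK] uses semistable bundles of all ranks below $r$.

**Rank two.** Here the quantum cohomology was studied by physical methods in [BJSV] and determined by Muñoz [Mu].

**Rank three.** Daemi and Xie [DX], and Daemi, Iida and Scaduto [DIS], studied the $U(3)$ instanton homology of $S^1\times\Sigma$, which is the expected gauge theoretical counterpart of $QH^*(N)$. They found the eigenvalues on its simple type part. We know of no earlier determination of $QH^*(N)$, or of its spectrum, for any $r\ge3$.

### 1.3 Main results

In section 2 we study the Hall product $*:H_\alpha\otimes H_\beta\to H_{\alpha+\beta}$, which is integration over quot spaces. For nonzero classes $\alpha=(s,e)$ and $\beta$ with $\alpha+\beta=(r,d)$, put
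$$n(\alpha):=re-ds,\qquad [a,b]_q:=a*b-(-1)^{|a||b|}q^{n(\alpha)}\,b*a\qquad(a\in H_\alpha,\ b\in H_\beta).$$
In section 3 we prove two descriptions of the ring.

**Theorem A.** *There is a surjective morphism of graded $\mathbb C[q]$-algebras $\kappa:\mathbb A[q]\to QH^*(M)$ which reduces modulo $q$ to the Atiyah–Bott map. Its kernel is spanned over $\mathbb C[q]$ by the elements $[a,b]_q$ with $n(\alpha)>0$.*

**Theorem B.** *The ring $QH^*(M)[q^{-1}]$ is the quotient of $\mathbb A[q^{\pm1}]$ by the relations stating that*
$$Y(x-\tau)+\frac{(-q)^r}{Y(x)}\tag{R1}$$
*and, for two consecutive integers $e$,*
$$\Big(1-\frac{(-q)^r}{Y_0(x)^2}\Big)^{2g-2}F_e(x)+q^{re-d}\,G_e(x)\tag{R2}$$
*are polynomials in $x$. The ring $QH^*(M)$ is the image of $\mathbb A[q]$ in this quotient.*

Thus the relations are the Künneth components of the coefficients of the negative powers of $x$. Once $q$ is inverted, no auxiliary bundles of higher rank are needed.

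In section 4 we solve these equations. Fix $n>0$ with $n\equiv-d\bmod r$.

**Theorem C.** *Give $q$ a value in $\mathbb C^*$. The algebra morphisms $QH^*(N)\to\mathbb C$ with this value of $q$ correspond bijectively to the pairs $(P,U)$ of monic polynomials of degrees $r$ and $r(g-1)+n$ such that $P$ has no term $x^{r-1}$ and*
$$D\,\big(U^2-4(-1)^{r(g-1)}(-q)^nD^{g-1}\big),\qquad D:=P^2-4(-q)^r,$$
*is a square in $\mathbb C[x]$. The value of $c_1(N)$ at $(P,U)$ is $2r$ times the sum of the roots of $U$.*

In rank two every solution has a Chebyshev polynomial as $P$. In rank three other solutions appear. Finally, Theorem 4.1 identifies the Frobenius form of $QH^*(M)$ with invariants of moduli spaces of rank $r$ sheaves on $\mathbb P^1\times\Sigma$.

Several ideas come from earlier work.

- The description of classical relations by Hall products is due to Franzen and Reineke in the case of quivers [FR].
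- The map $\kappa$ is a version of Woodward's quantum Kirwan map [W] and of the quantum tautological classes of [PSZ].
- Quasimaps to stacks of sheaves, and the use of Hartogs extension to apply Zhou's wall-crossing argument [Z] to them, are due to Nesterov [Nes].
- Hecke modifications of vortices appear in [BDGHK]. Twisted traces are related to quasimaps in work on the quantum Hikita conjecture [DKK].
- Relation (R1) is a form of Nekrasov's $qq$-character equation [Nek], and $y^2=D(x)$ is the Seiberg–Witten curve of $SU(r)$.

## 2 Quot spaces and the Hall product

In each degree, the cohomology of $\mathcal C_\alpha$ can be computed on an open substack of finite type. We use this without further comment. The symbol ${\rm Res}$ denotes the coefficient of $x^{-1}$.

### 2.1 Generation properties

Let $\mathcal C_{\alpha,\beta}$ be the stack of exact sequences $0\to A\to E\to B\to0$ with $A$, $B$ of classes $\alpha$, $\beta$. It has two projections
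$$\mathcal C_\alpha\times\mathcal C_\beta\xleftarrow{\ \pi\ }\mathcal C_{\alpha,\beta}\xrightarrow{\ p\ }\mathcal C_{\alpha+\beta}.$$
The map $\pi$ is a vector bundle stack, so $\mathcal C_{\alpha,\beta}$ is smooth and $\pi^*$ is an isomorphism. The map $p$ is projective, its fibres are quot spaces, and its relative tangent complex is $R{\rm Hom}(A,B)$. The Hall product
$$a*b:=p_*\pi^*(a\otimes b)$$
is associative and lowers degrees by $2\chi(A,B)$.

Direct sum makes $H_\alpha\otimes H_\beta$ a module over $H_{\alpha+\beta}$. By the projection formula, the products in both orders are linear for this structure. If $\beta$ has positive rank, the module is generated by $H_\alpha\otimes1$, because ${\rm ch}(B)={\rm ch}(E)-{\rm ch}(A)$.

We regard $H^*({\rm Pic}^e)[x]$ as a subring of $H_{(1,e)}$ via $\det:\mathcal C_{(1,e)}\to{\rm Pic}^e\times B\mathbb C^*$. Torsion sheaves are considered semistable of slope $+\infty$.

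**Lemma 2.1.**

*i) The kernel of $H_\gamma\to H^*(\mathcal C_\gamma^{ss})$ is the sum of the spaces $H_\alpha*H_\beta$ with $\alpha+\beta=\gamma$ and $\mu(\alpha)>\mu(\beta)$.*

*ii) The algebra $\bigoplus_{\gamma\ne0} H_\gamma$ is generated by $H_{(0,1)}$ and the spaces $H_{(1,e)}$.*

*iii) $H_{(1,e)}=H^*({\rm Pic}^e)[x]+H_{(0,1)}*H_{(1,e-1)}$.*

**Proof:** i) These products are supported on the unstable locus, so they lie in the kernel.

Enumerate the Harder–Narasimhan strata compatibly with the order of their polygons. The union $\mathcal U_j$ of the first $j$ strata is open. Suppose that $h\in H_\gamma$ vanishes on $\mathcal U_{j-1}$, and let the $j$-th stratum have type $(\nu_1,\dots,\nu_l)$. Then $h|_{\mathcal U_j}$ is the Gysin image of a class in $\bigotimes_iH^*(\mathcal C^{ss}_{\nu_i})$. This class lifts to $\bigotimes_iH_{\nu_i}$ by [AB].

Over $\mathcal U_j$, the stack of all filtrations of type $(\nu_1,\dots,\nu_l)$ coincides with the $j$-th stratum. Hence, after subtracting a sum of products $a_1*\dots*a_l$, the class $h$ vanishes on $\mathcal U_j$. The codimensions of the strata tend to infinity, so finitely many steps reduce $h$ to zero.

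ii) The space $H_\alpha*H_\beta$ is an ideal of $H_{\alpha+\beta}$. It therefore suffices to find, for every other $\gamma$, a decomposition for which this ideal contains $1$.

For $\gamma=(0,m)$ with $m\ge2$, take $\alpha=(0,1)$; then $1*1=m$. For $\gamma$ of rank at least two, take $\alpha=(1,e)$ with $e\ll0$. Near a given vector bundle, $p$ is then smooth, and its fibre is a projective bundle over ${\rm Pic}^e$. The point class of ${\rm Pic}^e$, multiplied by a suitable power of $-x$, pushes forward to $1$.

iii) The subring $H^*({\rm Pic}^e)[x]$ maps isomorphically onto $H^*(\mathcal C^{ss}_{(1,e)})$. Now apply i) and the torsion case of ii). ∎

### 2.2 Quot spaces of points

Let $V=[V^0\to V^1]$ be a complex of vector bundles on a smooth stack, and let $\mathbb P(V)\subset\mathbb P(V^0)$ be the locus of lines in the kernel. It is the zero locus of a section of $V^1(1)$. If it has the expected dimension, the push-forward of a polynomial $\varphi(x)$ is
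$$
\begin{cases}\ \ \,{\rm Res}\ \varphi/{\rm eu}(V\otimes\mathcal L)&\text{if }x=c_1(\mathcal O(1)),\\ -{\rm Res}\ \varphi/{\rm eu}(V\otimes\mathcal L^{-1})&\text{if }x=c_1(\mathcal O(-1)).\end{cases}\tag{1}$$

We have $H_{(0,1)}=H^*(\Sigma)[x]$.

**Lemma 2.2.** *For $t\in H_{(0,1)}$ and $1\in H_{(r,d-1)}$ one has*
$$1*t=\int_\Sigma{\rm Res}\ \frac{t}{Y(x)},\qquad t*1=(-1)^{r+1}\int_\Sigma{\rm Res}\ t\,Y(x-\tau).$$

**Proof:** Over $\mathcal C\times\Sigma$, the two stacks of exact sequences are $\mathbb P(V)$ for
$$V=R{\rm Hom}(\mathcal E,\mathcal O_p)=\mathcal E_p^\vee\qquad\text{and}\qquad V=R{\rm Hom}(\mathcal O_p,\mathcal E)=\mathcal E_p\otimes T_p\Sigma\,[-1].$$
Both have the expected dimension, so (1) applies. ∎

### 2.3 Quot spaces in rank one

Let $f\in H^*({\rm Pic}^e)[x]\subset H_{(1,e)}$. We compute $1*f$ and $f*1$ in $H$. Identify the components of the Picard variety by twisting with $\mathcal O(p_0)$. Then
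$$F_{e+1}=(-1)^rY_0F_e,\qquad G_{e+1}=G_e/Y_0 .\tag{2}$$

**Proposition 2.3.** $\displaystyle 1*f=\int_{{\rm Pic}^e}{\rm Res}\ f\,G_e$.

**Proof:** Let $Z$ be the stack of nonzero maps $E\to L$, with $E\in\mathcal C$ and $L$ a line bundle of degree $e$. It has the form $\mathbb P(V)$ over $\mathcal C\times{\rm Pic}^e$.

A map whose cokernel has length $m$ consists of a surjection onto a line bundle of degree $e-m$ and an effective divisor of degree $m$. These maps form a locus whose dimension is the expected dimension of $Z$ minus $(r-1)m$. Since $r\ge2$, the stack $Z$ has the expected dimension, and its smooth open part $m=0$ is dense.

A family of sheaves $B$ of rank one has a canonical, fibrewise nonzero map $B\to\det B$, given by the maximal minors of a resolution. Composition with it defines a proper birational map $\mathcal C_{(r-1,d-e),(1,e)}\to Z$. Now apply (1). ∎

For the product in the other order we must allow subsheaves with torsion. Let $T$ be the universal sheaf on $\mathcal C_{(0,m)}$, and put
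$$\ell:=\ell_e\otimes(\det T)^{-1},\qquad \Phi_m:=\frac{{\rm eu}\,R{\rm Hom}(T,\ell)\ {\rm eu}\,R{\rm Hom}(\ell,T)}{{\rm eu}\,R{\rm Hom}(\ell,\mathcal E)} .$$
This is a Laurent series in $x^{-1}$ with coefficients in $H_{(0,m)}\otimes H\otimes H^*({\rm Pic}^e)$. We define $\Phi_m*1$ and $1*\Phi_m$ coefficientwise, linearly over the last two factors. For $m=0$ both equal $F_e$.

**Proposition 2.4.** $\displaystyle f*1=-\sum_{m\ge0}\int_{{\rm Pic}^e}{\rm Res}\ f\cdot(\Phi_m*1)$.

**Proof:** The sum is finite, because the leading exponent of $\Phi_m$ decreases by $r$ at each step.

We test the identity on the family
$$\mathcal E=E_0\oplus T_1\oplus\dots\oplus T_l$$
over $\Sigma^l$. Here $E_0$ is a fixed bundle of rank $r$ and degree $d-l$, and $T_j=\mathcal O_{p_j}$ has weight $\xi_j$ under $(\mathbb C^*)^l$. For $\gamma\in H^*(\Sigma)$, the classes $\int_\Sigma\gamma\,({\rm ch}(\mathcal E)\,{\rm td}_\Sigma)_{i+1}$ of positive degree restrict to the power sums $\sum_j\gamma(p_j)\xi_j^i/i!$. In any given degree these satisfy no relations when $l$ is large. So it suffices to prove the identity for these families.

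For $J\subset\{1,\dots,l\}$ put
$$T_J:=\bigoplus_{j\in J}T_j,\qquad \ell_J:=\ell_e\Big(-\sum_{j\in J}p_j\Big),\qquad A_J:=\ell_J+T_J,$$
$$\Omega_J:=\frac{f\,\Phi_{|J|}(T_J)}{{\rm eu}\,R{\rm Hom}(T_J,\mathcal E-T_J)}=\frac{f}{{\rm eu}\big(R{\rm Hom}(A_J,\mathcal E-A_J)+R\Gamma(\mathcal O_\Sigma)\big)} .\tag{3}$$
This is a rational function of $x$ with poles only at $0,\xi_1,\dots,\xi_l$.

We apply virtual localization [GP] to both sides of the identity. The fixed subsheaves of rank one are the sums $L\oplus T_J$, with $L\subset E_0$ a line bundle. By (1),
$$f*1=-\sum_J\int_{{\rm Pic}^e}{\rm res}_{x=0}\,\Omega_J\,dx .$$
The fixed torsion subsheaves are the $T_J$. Hence the right hand side of the proposition is the same expression with the sum of all finite residues in place of the residue at $0$.

It remains to cancel the residues at $x=\xi_j$. Let $j\notin J$ and $J':=J\cup\{j\}$. Put $w:=c_1(\ell_J|_{p_j})$, which is $x$ plus a nilpotent class. The only factor of $\Omega_J$ singular at $\xi_j$ is
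$$1/{\rm eu}\,R{\rm Hom}(\ell_J,T_j)=1/(\xi_j-w).$$
The only such factor of $\Omega_{J'}$ is
$${\rm eu}\,R{\rm Hom}(T_j,\ell_{J'})=1/(w-\xi_j).$$
On substituting $w=\xi_j$, the class $T_j$ becomes $\ell_J|_{p_j}$, so $A_J=A_{J'}$. By the last expression in (3), the remaining factors then agree. The two residues are therefore opposite. ∎

**Lemma 2.5.** $\displaystyle\sum_{m\ge0}q^{rm}\,(1*\Phi_m)=\Big(1-\frac{(-q)^r}{Y_0^2}\Big)^{2g-2}F_e$.

**Proof:** The stack of torsion sheaves of length $m$ with a full flag has degree $m!$ over $\mathcal C_{(0,m)}$. Let its successive quotients be supported at $p_1,\dots,p_m$, with weights $\xi_1,\dots,\xi_m$. On $\Sigma^m$, let $\delta_{ij}$ be the classes of the diagonals, and let $\tau_i$, $Y^{(i)}$ be the pull-backs of $\tau$, $Y$ from the $i$-th factor. Put $w_i:=c_1(\ell|_{p_i})$.

Iterating the first formula of Lemma 2.2 shows that $m!\,(1*\Phi_m)$ is the coefficient of $(\xi_1\cdots\xi_m)^{-1}$ in
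$$\int_{\Sigma^m}\frac1{{\rm eu}\,R{\rm Hom}(\ell,\mathcal E)}\prod_i\frac1{Y^{(i)}(\xi_i)}\Big(-1+\frac{\tau_i}{w_i+\tau_i-\xi_i}\Big)\prod_{i<j}\Big(1-\frac{\delta_{ij}}{\xi_j-\xi_i+\delta_{ij}}\Big).$$
The expansion is taken for $|x|\gg|\xi_m|\gg\dots\gg|\xi_1|$.

Multiply out the brackets. Call the fraction with numerator $\tau_i$ an arrow from $i$ to $x$, and the fraction with numerator $\delta_{ij}$ an arrow from $i$ to $j$. If no arrow starts at $i$, the term is $O(\xi_i^{-r})$ and contributes nothing, since $r\ge2$.

Each arrow has degree at least two in $H^*(\Sigma^m)$. Hence exactly one arrow starts at each $i$, and everything except the numerators of the arrows can be reduced modulo $H^{>0}(\Sigma^m)$. This replaces $w_i+\tau_i$ by $x$ and $Y^{(i)}$ by $Y_0$. By (2), it replaces the first factor by $(-1)^{rm}Y_0^{-m}F_e$.

If $\varphi(\xi)$ has only negative powers, the coefficient of $\xi^{-1}$ in $\varphi(\xi)/(\eta-\xi)$ is $\varphi(\eta)$. Applying this for $i=1,\dots,m$ in turn, we see that each choice of arrows gives $Y_0(x)^{-m}$ times the product of its numerators. These products add up to
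$$\int_{\Sigma^m}\prod_i\Big(\tau_i+\sum_{j>i}\delta_{ij}\Big)=\prod_{i=1}^m(2-2g+m-i).$$
After division by $m!$, this is the coefficient of $z^m$ in $(1-z)^{2g-2}$. ∎

## 3 The invariants and the presentation of the ring

### 3.1 Moduli spaces of quasimaps

Since $r$ and $d$ are coprime, some product $\lambda$ of powers of $\det R\Gamma(\mathcal E)$ and $\det\mathcal E_{p_0}$ has weight one under scalars. Let $\mathcal X$ be the stack of sheaves in $\mathcal C$ with a trivialization of $\lambda$. Then $\mathcal C=\mathcal X\times B\mathbb C^*$, and $M$ is open in $\mathcal X$. A map to $\mathcal X$ is a flat family of sheaves, up to twisting by a line bundle from the base.

The composition $H^*(\mathcal X)\to H\to\mathbb A$ is an isomorphism, and we identify the two rings. Since $\lambda$ is multiplicative in exact sequences, the factor $B\mathbb C^*$ splits off the whole diagram defining the Hall product. We write $\mathcal X_{\alpha,\beta}\to\mathcal X$ for the resulting maps.

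Let $C$ be a nodal curve of genus zero. A *quasimap* is a map $C\to\mathcal X$ which sends all but finitely many smooth points into $M$. If $E$ is the corresponding sheaf on $C\times\Sigma$, its *degree* $k$ is defined by
$$2k:=\deg T_{\mathcal X}|_C=\int_{C\times\Sigma}\big(c_1(E)^2-2r\,{\rm ch}_2(E)\big).$$

Let $t\in C$ be a smooth point, let $i$ be the inclusion of $\{t\}\times\Sigma$, and let $0\to A\to E_t\to B\to0$ be exact, with $A$ of class $\alpha$. The *Hecke modification* $E':=\ker(E\to i_*B)$ is again a quasimap. Its fibre at $t$ fits into an exact sequence
$$0\to B\otimes T_t^*C\to E'_t\to A\to0 .\tag{4}$$
From ${\rm ch}(E')={\rm ch}(E)-{\rm ch}(i_*B)$ one finds that its degree is $k-n(\alpha)$.

**Lemma 3.1.** *The degree $k$ is a non-negative integer, and it vanishes only for constant maps to $M$. The fibres of all quasimaps of degree at most $k_0$ form a bounded family.*

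**Proof:** We may assume $C=\mathbb P^1$. By Langton's theorem [HL, Theorem 2.B.1], finitely many Hecke modifications with $n(\alpha)>0$ turn a quasimap into a morphism to $M$. This proves the first statement. Applied to $E'$, it gives $n(\alpha)\le k$ for every subsheaf of every fibre. This bounds the torsion and the slopes of the fibres. ∎

For $m\geq2$, let $Q_{m|l}(k)$ be the stack of stable quasimaps of degree $k$ with $m$ heavy and $l$ light markings, as in [CK].

- Heavy markings are distinct smooth points which map into $M$.
- Light markings are smooth points different from the heavy ones. They may coincide, and they may map anywhere in $\mathcal X$.
- Every component has at least two points which are nodes or heavy markings. If it has exactly two, it has positive degree or carries a light marking.

We use two results about a GIT quotient $W/\!/G$. Here $W$ is affine, $W^{ss}=W^s$ is smooth with a free action of the reductive group $G$, and the quotient is projective.

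**(Q1)** [CKM], [CK]. The stacks of $\varepsilon$-stable quasimaps to $[W/G]$, for $0^+\le\varepsilon\le\infty$, are proper Deligne–Mumford stacks. So are their variants with light markings or a parametrized component.

**(Q2)** [Z]. If $W$ is a local complete intersection, the change of the three-point invariants at a wall for $\varepsilon$ is a sum of invariants each containing an additional insertion $\mu_\beta(-\psi)$, $\beta\ne0$. Here $\mu_\beta(z)$ is the polynomial part of $zI_\beta(z)$, and $I_\beta$ is the term of class $\beta$ in the small $I$-function.

Zhou proves (Q2) by virtual localization on a proper master space of prestable quasimaps with additional data. The hypothesis on $W$ serves to make the obstruction theory perfect. We will apply his proof to an open and closed substack on which all quasimaps take values in the smooth part of $[W/G]$.

**Proposition 3.2.** *The stack $Q_{m|l}(k)$ is a proper Deligne–Mumford stack with a virtual class of dimension $\dim M+2k+m+l-3$. The invariants of the stacks $Q_{3|0}(k)$ are the structure constants of $\star$.*

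**Proof:** Fix $k_0\ge k$. By Lemma 3.1, the fibres of quasimaps of degree at most $k_0$ are $b$-regular for all large $b$. For $b'\gg b\gg0$, consider the functor
$$E\longmapsto\big(H^0(E(b))\otimes H^0(\mathcal O(b'-b))\to H^0(E(b'))\big).$$
By [AK], it embeds the stack of $b$-regular sheaves of class $(r,d)$ as a locally closed substack of a stack of Kronecker modules. It takes stable bundles to stable modules.

Let $W^\circ$ be the corresponding smooth irreducible subvariety of the space of Kronecker modules, let $W$ be its closure, and put $G:=(GL\times GL)/\mathbb C^*$. Then $[W^\circ/G]$ is open in both $\mathcal X$ and $[W/G]$. The variety $M$ is proper, open and dense in $W/\!/G$, and it consists of stable points. Hence $W^{ss}=W^s$ and $W/\!/G=M$. By Riemann–Roch, the degree of the polarizing character on a quasimap to $\mathcal X$ is a fixed positive multiple of $k$.

**Claim:** *The quasimaps to $\mathcal X$ of degree at most $k_0$ form an open and closed substack of the stack of prestable genus zero quasimaps to $[W/G]$.*

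Among the quasimaps of the relevant classes, they are those with image in $[W^\circ/G]$. This is an open condition.

Consider a family $\mathfrak C\to[W/G]$ over a discrete valuation ring whose generic member satisfies it. Outside a finite set $Z$ of smooth points of the special fibre, it is given by a flat family of sheaves $E$. Let $j$ be the inclusion of $(\mathfrak C\setminus Z)\times\Sigma$. Near $Z\times\Sigma$ the sheaf $E$ is torsion free, so $j_*E$ is coherent. Local parameters of $\mathfrak C$ at a point of $Z$ form a regular sequence on $j_*E$, so $j_*E$ is flat over $\mathfrak C$.

Thus $j_*E$ is a family of quasimaps to $\mathcal X$ of degree at most $k_0$, and it takes values in $[W^\circ/G]$. Two maps $\mathfrak C\to[W/G]$ which agree outside $Z$ agree everywhere, by Hartogs' theorem and because $W$ is affine. This proves the claim.

Properness now follows from (Q1). Since $W^\circ$ is smooth, the obstruction theory of [CKM] is perfect on our substack. Its rank is given by Riemann–Roch.

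The claim also defines an open and closed substack of Zhou's master space, with a perfect obstruction theory. Its fixed loci are described by cutting the curve into pieces, and a quasimap has image in $[W^\circ/G]$ exactly when all its pieces do. Localization on this substack therefore gives (Q2) with the $I$-function of $\mathcal X$.

A quasimap of degree $k$ has Chern number $2k$. So the corresponding term $I_k(z)$ is homogeneous of complex degree $-2k$, where $z$ has degree one. For $k>0$, the series $zI_k(z)$ then contains only negative powers of $z$. All wall-crossing terms vanish. ∎

### 3.2 The quantum Kirwan map

Let ${\rm ev}_1$, ${\rm ev}_2$ be the evaluations at the heavy markings of $Q_{2|1}(k)$, and let ${\rm ev}_\bullet$ be the evaluation at the light marking. For $u\in\mathbb A$ and $\gamma\in H^*(M)$ put
$$K(u)\gamma:=\sum_kq^k\,{\rm ev}_{2*}\big({\rm ev}_\bullet^*u\cdot{\rm ev}_1^*\gamma\cap[Q_{2|1}(k)]^{vir}\big),\qquad \kappa(u):=K(u)1 .$$
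These expressions are homogeneous, so the sums are finite. We extend them linearly over $\mathbb C[q]$. Since $Q_{2|1}(0)=M$, we have $\kappa(u)\equiv u|_M$ modulo $q$.

**Proposition 3.3.** *The map $\kappa$ is a morphism of graded $\mathbb C[q]$-algebras.*

**Proof:** Nodes map into $M$, so the virtual classes satisfy the usual splitting axiom with the diagonal of $M$ [CKM]. We apply it to two cross ratio maps.

The fibre of $Q_{2|2}(k)\to\mathbb P^1$ where the light markings coincide is $Q_{2|1}(k)$. A fibre where they are separated by a node gives the sum of the virtual classes of $Q_{2|1}(k_1)\times_MQ_{2|1}(k_2)$, for $k_1+k_2=k$. Hence $K(uv)=K(u)K(v)$.

Comparing two boundary fibres of $Q_{3|1}(k)\to\mathbb P^1$, and using Proposition 3.2, gives
$$K(u)(\gamma\star\gamma')=(K(u)\gamma)\star\gamma' .$$
With $\gamma=1$, this says that $K(u)$ is quantum multiplication by $\kappa(u)$. Therefore $\kappa(uv)=\kappa(u)\star\kappa(v)$. Finally $\kappa(1)=1$ for degree reasons. ∎

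### 3.3 Hecke modifications and Hall commutators

**Proposition 3.4.** *If $n(\alpha)>0$, then $\kappa([a,b]_q)=0$.*

**Proof:** Put $Q^{\alpha,\beta}(k):=Q_{2|1}(k)\times_{\mathcal X}\mathcal X_{\alpha,\beta}$, using ${\rm ev}_\bullet$. This stack parametrizes quasimaps $E$ together with a sequence $0\to A\to E_\bullet\to B\to0$.

The curve is a chain. The component containing $\bullet$ has two further special points, which trivialize $T_\bullet C$ in families. Hence Hecke modification and (4) define a map
$$Q^{\alpha,\beta}(k)\longrightarrow Q^{\beta,\alpha}(k-n(\alpha)).\tag{5}$$
It preserves stability, because only the component carrying the light marking is changed. It commutes with ${\rm ev}_1$, ${\rm ev}_2$ and with the map which records $(A,B)$. A second modification gives
$$\ker(E'\to i_*A)=E(-\bullet),$$
with the original sequence at $\bullet$. This is the original point of $Q^{\alpha,\beta}(k)$, so (5) is an isomorphism.

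We compare the virtual classes. The obstruction theory of $Q_{2|1}(k)$ comes from the derived stack of maps from the universal curve to $\mathcal X$. By functoriality of virtual pull-backs [Ma], $p^![Q_{2|1}(k)]^{vir}$ is the virtual class of the derived fibre product $Q^{\alpha,\beta}(k)$.

Over a derived base, define $E':=E\times_{i_*i^*E}i_*A$. There are natural equivalences
$${\rm fib}(E'\to i_*A)\simeq E(-\bullet),\qquad{\rm fib}(i^*E'\to A)\simeq B\otimes T^*_\bullet C .$$
The second follows from the fact that the counit $i^*i_*X\to X$ has fibre $X\otimes T^*_\bullet C[1]$. Thus (5) and its inverse are defined on the derived stacks, and they are inverse equivalences there. In particular, (5) identifies the virtual classes.

By the projection formula, the coefficient of $q^k$ in $K(a*b)\gamma$ is
$${\rm ev}_{2*}\big(a(A)\,b(B)\,{\rm ev}_1^*\gamma\cap[Q^{\alpha,\beta}(k)]^{vir}\big).$$
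By (5), this is the coefficient of $q^{k-n(\alpha)}$ in $(-1)^{|a||b|}K(b*a)\gamma$. For $k<n(\alpha)$ both stacks are empty, by Lemma 3.1. ∎

**Proof of Theorem A:** Let $I\subset\mathbb A[q]$ be the span of the commutators in the statement. It is an ideal by section 2.1. It is homogeneous, because $\chi(B,A)-\chi(A,B)=2n(\alpha)$. By Propositions 3.3 and 3.4, we obtain a morphism
$$\bar\kappa:\mathbb A[q]/I\to QH^*(M).$$
By [AB] and Lemma 2.1 i), it is an isomorphism modulo $q$. The graded Nakayama lemma shows that it is surjective.

The target is free over $\mathbb C[q]$, so the kernel $\mathfrak k$ satisfies $\mathfrak k=q\mathfrak k$. Since $\mathfrak k$ is graded and bounded below, it vanishes. ∎

### 3.4 The explicit relations

**Proof of Theorem B:** We work in $H[q^{\pm1}]$ and pass to $\mathbb A$ at the end. Let $I'$ be the span of all the $[a,b]_q$. The sign of $n(\alpha)$ is now irrelevant, since $[b,a]_q$ is a unit times $[a,b]_q$. Associativity gives
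$$[a_1*a_2,b]_q=[a_1,a_2*b]_q\pm q^{n(\alpha_1)}[a_2,b*a_1]_q .\tag{6}$$
By Lemma 2.1 ii), $I'$ is therefore spanned by the commutators with $\alpha=(0,1)$ or $\alpha=(1,e)$. In both cases $\beta$ has positive rank. By section 2.1, $I'$ is generated as an ideal by those with $b=1$.

*Points.* By Lemma 2.2,
$$[t,1]_q=(-1)^{r+1}\int_\Sigma{\rm Res}\ t\,\Big(Y(x-\tau)+\frac{(-q)^r}{Y(x)}\Big).$$
So the commutators with $\alpha=(0,1)$ span the ideal $I_1$ defined by (R1). By (6) and the torsion case of Lemma 2.1 ii), $I_1$ contains all commutators with $\alpha$ of rank zero.

*Reduction to determinant classes.* We claim that, modulo $I_1$, every $[a,1]_q$ with $a\in H_{(1,e)}$ lies in the ideal generated by the $[f,1]_q$ with $f\in H^*({\rm Pic}^{e'})[x]$, $e'\in\mathbb Z$. We use induction on the degree $|a|$, for all $e$ simultaneously.

By Lemma 2.1 iii), we may assume $a=t*a'$, so that $|a|=|t|+|a'|+2$. By (6),
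$$[a,1]_q\equiv\pm q^r[a',1*t]_q\pmod{I_1}.$$
The class $1*t$ lives on a stack of sheaves of rank $r-1$ and has degree $|t|-2(r-1)$. Hence $a'\otimes(1*t)$ is an $H$-linear combination of classes $a''\otimes1$ with $|a''|\le|a|-2r$. The induction hypothesis applies to these.

*Determinant classes.* Modulo $I_1$ we have $\Phi_m*1\equiv q^{rm}(1*\Phi_m)$. Propositions 2.3 and 2.4 and Lemma 2.5 now give
$$[f,1]_q\equiv-\int_{{\rm Pic}^e}{\rm Res}\ f\,R_e\pmod{I_1},$$
where $R_e$ denotes the series (R2). By Poincaré duality on ${\rm Pic}^e$, the ideal $I'$ is thus defined by (R1) and by (R2) for all $e$.

Finally, $P:=Y_0+(-q)^r/Y_0$ is a polynomial modulo $I_1$, and (2) gives
$$R_{e+1}-(-1)^rP\,R_e+(-q)^rR_{e-1}=0 .$$
So two consecutive values of $e$ suffice. The last sentence of the theorem holds because $\kappa$ is surjective and $QH^*(M)$ has no $q$-torsion. ∎

## 4 The spectrum and the invariants of the ruled surface

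### 4.1 Solving the relations

**Proof of Theorem C:** Write $n=re-d$. An algebra morphism to $\mathbb C$ kills all odd classes, so $M$ and $N$ have the same spectrum. Let $\omega\in H^2(\Sigma)$ be the point class. A morphism $\mathbb A\to\mathbb C$ is the same as a series $Y=Y_0+Y_1\omega$ with
$$Y_0=x^r+O(x^{r-2}),\qquad Y_1=-d\,x^{r-1}+O(x^{r-2}),$$
and otherwise arbitrary complex coefficients. We impose the relations of Theorem B. A prime denotes $d/dx$.

*The curve.* The degree zero component of (R1) says that $P:=Y_0+(-q)^r/Y_0$ is a polynomial. Every monic $P$ of degree $r$ without a term $x^{r-1}$ arises from a unique $Y_0$. Put $y:=Y_0-(-q)^r/Y_0$. Then
$$y^2=D,\qquad 2Y_0=P+y,\qquad Y_0'/Y_0=P'/y .$$
The series $y$ is not rational. Otherwise it would be a polynomial, and $(P+y)(P-y)$ could not be a nonzero constant. Let $\mathcal O:=\mathbb C[x,y]\subset\mathbb C((x^{-1}))$, and let $\sigma$ be the involution $y\mapsto-y$ of its fraction field.

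*The series (R2).* Let $\theta\in H^2({\rm Pic}^e)$ be the theta class. Write ${\rm ch}(\mathcal E^\vee)=u_0+u_1\omega$. By Grothendieck–Riemann–Roch,
$${\rm ch}\,R{\rm Hom}(\mathcal E,\ell_e)=e^x\big(u_1+(e+1-g-\theta)u_0\big).$$
It follows that $G_e=D^{g-1}S^{-1}\exp(\theta P'/y)$, where $S=x^{r(g-1)+n}(1+O(x^{-1}))$ is determined by
$$\frac{S'}S=(2g-2)\frac{y'}y+\frac{Y_1}{Y_0}+(e+1-g)\frac{P'}y .\tag{7}$$
Given $P$, choosing $Y_1$ is equivalent to choosing such a series $S$.

Serre duality and (2) give $F_e=(-1)^{n+r(g-1)}Y_0^{2g-2}/G_e$. Put
$$c:=(-1)^{r(g-1)}(-q)^n,\qquad S^*:=cD^{g-1}/S .$$
Up to sign, the series $R_{e+i}$ for $i=0,1$ are
$$Y_0^i\,S\exp(-\theta P'/y)+(\sigma Y_0)^i\,S^*\exp(\theta P'/y).$$

For Laurent series $u$ and $v$, both $u+v$ and $uY_0+v\,\sigma Y_0$ are polynomials if and only if $yu\in\mathcal O$ and $v=\sigma u$. To see this, solve the two linear equations for $u$ and $v$. Since $\theta^j\ne0$ exactly for $j\le g$, the relations (R2) become
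$$(P'/y)^j\,yS\in\mathcal O\quad(0\le j\le g),\qquad S\cdot\sigma S=cD^{g-1}.\tag{8}$$

*Simplification.* We show that (8) is equivalent to
$$S\in\mathbb C(x,y)\ \text{ is integral over }\mathbb C[x],\qquad S\cdot\sigma S=cD^{g-1}.\tag{9}$$
The case $j=0$ of (8) makes the trace of $S$ a polynomial, so (8) implies (9).

Assume (9). We check the first condition of (8) over each $x_0\in\mathbb C$.

- If $D(x_0)\ne0$, then $\mathcal O$ is regular over $x_0$, and $y$ and $S$ are units there.
- At a simple root of $D$, the ring $\mathcal O$ is regular with local parameter $y$. The function $S$ has order $g-1$, so $(P'/y)^jyS$ has order $g-j\ge0$.
- At a root of multiplicity $m\ge2$, the polynomial $P'$ has order $m-1$, so $P'/y$ is integral. An integral element $u$ satisfies $yu\in\mathcal O$ locally, because $u$ and $yu$ have regular traces.

This proves the equivalence.

*The remaining relation.* Put $\rho:=S/y^{g-1}$. By (7), the $\omega$-component of (R1) is
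$$y\,Y_1/Y_0+(2g-2)Y_0'=y\rho'/\rho+(2g-2-e)P' .$$
We claim that (9) makes it a polynomial. Since $\rho\cdot\sigma\rho$ is constant, $y\rho'/\rho$ lies in $\mathbb C(x)$. Away from the multiple roots of $D$, the function $\rho$ is a unit and $dx/y$ generates the differentials, so there is no pole. At a multiple root $x_0$, measure orders in $x-x_0$. Then $y$ has order at least $1$ and $\rho'/\rho$ has order at least $-1$, so again there is no pole.

*Conclusion.* The spectrum is the set of pairs $(P,S)$ satisfying (9) with $S\sim x^{r(g-1)+n}$. Since $n>0$, the trace $U:=S+\sigma S$ is monic of degree $r(g-1)+n$, and
$$D\,(U^2-4cD^{g-1})=\big(y(S-\sigma S)\big)^2$$
is the square of a polynomial. Conversely, if the left hand side equals $V^2$ with $V$ monic, then $S:=\frac12(U+V/y)$ satisfies (9) and has the required leading term. The two constructions are inverse to each other.

Let $f_2:=\int_\Sigma c_2(\mathcal E)$. Modulo odd classes, $c_1(T_{\mathcal X})=2rf_2$ in $\mathbb A$. In degree two, $\kappa$ has no quantum correction, since $\deg q=4$. Now
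$$Y_1/Y_0=-d/x+f_2/x^2+\cdots,$$
so (7) gives $S=x^{r(g-1)+n}(1-f_2/x+\cdots)$. The degree of $\sigma S$ is smaller than that of $S$ by $2n\ge2$. Hence $f_2$ is the sum of the roots of $U$. ∎

### 4.2 Application: Eigenvalues of the first Chern class

**Chebyshev solutions.** Let $a^{2r}=(-q)^r$. Define $P$ by
$$P(z+a^2/z)=z^r+a^{2r}/z^r .$$
The curve $y^2=D$ is then rational, with $x=z+a^2/z$ and $\sigma z=a^2/z$. It has $r-1$ nodes, with preimages $z_j^\pm=ae^{\pm i\pi j/r}$.

By (9), the possible functions $S$ are
$$S=y^{g-1}z^n\prod_{j=1}^{r-1}\Big(\frac{z-z_j^+}{z-z_j^-}\Big)^{k_j},\qquad |k_j|\le g-1 .$$
Writing $a^2=-q\,e^{2\pi im/r}$, the norm condition in (9) becomes
$$mn\equiv\sum_j j\,(g-1-k_j)\pmod r .$$
It determines $m$ modulo $r$ from $(k_j)$. We obtain $(2g-1)^{r-1}$ points of the spectrum. At $q=1$, the corresponding eigenvalues of $c_1(N)\star$ are
$$\pm\,4r\,e^{i\pi m/r}\sum_{j=1}^{r-1}k_j\sin\frac{\pi j}r .$$
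In particular, $4r(g-1)\cot\frac\pi{2r}$ is always an eigenvalue.

**Rank two.** If $P$ is not of the form above, the curve is smooth of genus one. Then $\rho$ and $Y_0$ are units of $\mathcal O$, of degrees $n$ and $2$. Since $n$ is odd, a product of their powers would be a function of degree one, which is impossible. The eigenvalues at $q=1$ are therefore exactly
$$8k\,i^{\,g-1-k},\qquad |k|\le g-1,$$
in agreement with [Mu].

**Rank three.** Take $g=2$, $n=1$, $q=-1$, and
$$P=(x-\tfrac13)^2(x+\tfrac23)+2,\qquad U=(x+\tfrac23)(P+2).$$
Then
$$D=(x-\tfrac13)^2\,U,\qquad U+4(x-\tfrac13)^2=\big(x^2+\tfrac x3+\tfrac{16}9\big)^2 .$$
Hence $D(U^2+4D)$ is a square, and $(P,U)$ is a point of the spectrum. Its curve has geometric genus one, and $c_1(N)$ takes the value $-4$. By homogeneity, $\pm4i$ are eigenvalues at $q=1$.

Multiplying $S$ by $y^{g-2}$ gives a solution with the same $P$ and the same eigenvalue for every $g\ge2$. So in rank three the Chebyshev solutions never exhaust the spectrum.

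### 4.3 Comparison with the invariants of the ruled surface

Let $\mathcal M_k$ be the space of quasimaps of degree $k$ from a fixed $\mathbb P^1$. It parametrizes the torsion free sheaves on $\mathbb P^1\times\Sigma$ with $c_1^2-2r\,{\rm ch}_2=2k$ whose restriction to a general curve $\{t\}\times\Sigma$ belongs to $M$, up to twisting by $\mathcal O_{\mathbb P^1}(1)$.

By the proof of Proposition 3.2, $\mathcal M_k$ is proper and has a virtual class of dimension $\dim M+2k$. For $u\in\mathbb A$ define the Donaldson type invariant
$$GGW(u):=\sum_kq^k\int_{[\mathcal M_k]^{vir}}{\rm ev}_0^*\,u .$$
Its insertions are the tautological classes attached to cycles in $\{0\}\times\Sigma$.

**Theorem 4.1.** *One has $GGW(u)=\int_M\kappa(u)$. This is the only homogeneous $\mathbb C[q]$-linear functional $\mathbb A[q]\to\mathbb C[q]$ which reduces to $\int_M$ modulo $q$ and, after inverting $q$, annihilates the ideal defined by (R1) and (R2).*

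**Proof:** The proof of Proposition 3.4, with the point $0$ in place of the light marking, shows that $GGW$ annihilates $\ker\kappa$. It is homogeneous by the dimension formula, and it reduces to $\int_M$ because $\mathcal M_0=M$.

By Theorem B, any functional with the stated properties factors through $QH^*(M)$. By Poincaré duality it has the form $u\mapsto\int_M\kappa(u)\star\zeta$ for a unique $\zeta\in QH^*(M)$. Homogeneity forces $\zeta$ to have degree zero, so it is a scalar. Reduction modulo $q$ gives $\zeta=1$. ∎

**Remarks:**

1. Theorems A, B and 4.1 determine $QH^*(N)$ as a graded Frobenius algebra, together with the element $c_1(N)$. We have not given a closed formula for the quantum corrections $\kappa(u)-u|_M$ in degrees at least four.

2. Theorem C implies that its polynomial equation has only finitely many solutions. The local algebra at each solution is given by Theorem B. We have not computed the dimensions of these algebras.

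3. All invariants here are algebro-geometric. We do not prove an identification with instanton Floer homology in rank $r\ge3$.
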